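\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,a4wide,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Sph}{\mathbb{S}^3}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\sk}{\operatorname{sk}}

\title[A loop theorem for the Jones polynomial]{A loop theorem for the Jones polynomial \\ via taut triangulations}
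\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a compact connected $3$-dimensional submanifold of $\Sph$ and let $\lambda$ be a simple closed curve on its boundary. We prove that $\lambda$ bounds a disc in the exterior of $V$ if and only if adding $\lambda$ to any link in $V$ multiplies the Kauffman bracket by the value of a trivial loop.

Thus the Jones polynomials of the satellites of a connected spatial graph determine which curves bound discs in its exterior. As a consequence, quantum invariants, and hence finite type invariants, characterise every connected spatial graph whose exterior is a handlebody. This covers planar graphs, braids, fibre surfaces and knots with a tunnel system.

The proof gives an algebraic form to the role that angle structures play in the Teichm\"uller TQFT. We construct taut triangulations without loops for all taut balanced sutured manifolds, and we show that the exponents of their quantum gluing equations satisfy a one-sided bound.
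\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The volume conjecture and the AJ conjecture both predict that quantum invariants see the geometry of a $3$-manifold. A first test of any such prediction is whether they see its compressing discs. In this paper we show that they do, for the exterior of every connected submanifold of $\Sph$.

Our starting point is the work of Ben Aribi and Wong \cite{BAW} on the Teichm\"uller TQFT of Andersen and Kashaev \cite{AK}. There the positivity of an angle structure makes a state integral converge. The Neumann--Zagier equations then control its asymptotics, and through them the difference equations that it can satisfy. We bring these two ingredients to the Jones polynomial. The Neumann--Zagier equations become exact relations between tangles running along the edges of a triangulation, and the positivity of the angles becomes an inequality on the exponents of these relations. No asymptotic analysis is involved.

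\subsection{The loop theorem}

Let $\langle L\rangle\in\Z[A^{\pm1}]$ be the Kauffman bracket of a framed link $L\subset\Sph$, with $\langle\emptyset\rangle=1$. A trivial loop has bracket $\delta=-A^2-A^{-2}$. A curve on a surface is always framed by that surface. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $V\subset\Sph$ be a compact connected $3$-dimensional submanifold, and let $\lambda\subset\partial V$ be a simple closed curve. The following are equivalent.
\begin{enumerate}
\item The curve $\lambda$ bounds a properly embedded disc in the exterior of $V$.
\item For every framed link $L$ in the interior of $V$, we have $\langle L\cup\lambda\rangle=\delta\,\langle L\rangle$.
\end{enumerate}
\end{theorem}

It is clear that (1) implies (2). The converse will be proved in Section \ref{sec:proof}. It says that whenever $\lambda$ fails to bound a disc, the ordinary Jones polynomial of some link witnesses this failure.

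\subsection{Embeddings characterised by their quantum invariants}

Let $\iota\colon H\to\Sph$ be an orientation-preserving embedding of a handlebody, for instance a neighbourhood of a connected ribbon graph. Its \textit{bracket function} sends a framed link $L\subset H$ to $\langle\iota(L)\rangle$. For a knot with the zero framing, it carries the same information as the sequence of colored Jones polynomials.

\begin{corollary}\label{cor:free}
Let $\iota,\iota'\colon H\to\Sph$ have the same bracket function.
\begin{enumerate}
\item A simple closed curve of $\partial H$ bounds a disc in the exterior of $\iota$ if and only if it bounds one in the exterior of $\iota'$.
\item If the exterior of $\iota$ is a handlebody, then an orientation-preserving homeomorphism of $\Sph$ carries $\iota$ to $\iota'$.
\end{enumerate}
\end{corollary}

Nothing is assumed about the exterior of $\iota'$. Vassiliev's conjecture, in its form for graphs and tangles, predicts that finite type invariants separate all embeddings. We obtain it whenever one of the two embeddings has a handlebody exterior.

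\begin{corollary}\label{cor:vassiliev}
Each of the following is distinguished from every other object of its kind by its bracket function, and hence by finite type invariants:
\begin{enumerate}
\item a connected planar ribbon graph, among all its embeddings in $\Sph$;
\item a framed braid or rational tangle, among all framed tangles of arcs with the same endpoints and the same pairing of endpoints;
\item a fibre surface, among all embeddings of that surface in $\Sph$;
\item the union of a link and a tunnel system, among all embeddings of that ribbon graph.
\end{enumerate}
\end{corollary}

When $V$ is a solid torus, Theorem \ref{thm:main} specialises to the following well-known prediction of both the volume conjecture \cite{MM} and the AJ conjecture \cite{DG}.

\begin{corollary}\label{cor:knot}
If $K$ is a non-trivial knot, its normalised colored Jones polynomial $J_{K,n}$ differs from $1$ for all but finitely many $n$.
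\end{corollary}

\subsection{Taut triangulations and their gluing equations}

The proof rests on two further results. The first provides the triangulations. A \textit{taut triangulation} of a sutured manifold (Definition \ref{def:taut}) has all its vertices on the sutures, and its tetrahedra are flat, with angles $(0,0,\pi)$. It is \textit{loop-free} if no edge has both ends at the same vertex.

\begin{theorem}\label{thm:triang}
Every taut balanced sutured manifold $(M,\gamma)$ has a loop-free taut triangulation. It can be chosen to contain all the interior edges of given loop-free triangulations of $R_+$ and $R_-$.
\end{theorem}

To such a triangulation $X$ we attach in Section \ref{sec:ptolemy} a module $\cN_X$ over a quantum torus $\cA_X$. The module is presented by one three-term relation per tetrahedron, and it has a distinguished element $\emptyset$. The torus is generated by the boundary edges, and plays the role of the algebra $\langle\hat M,\hat L\rangle$ in the AJ conjecture. The second result says that $\emptyset$ cannot behave like an eigenvector whose eigenvalue is a non-trivial power of $A$.

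\begin{theorem}\label{thm:exp}
Let $X$ be a loop-free taut triangulation. Let $Y\in\cA_X$ be a non-central Weyl-ordered monomial of degree zero at every vertex, and let $c=\pm A^j$ with $j$ a non-zero integer. Then in $\cN_X$ we have
\[
\emptyset\in\cA_X\,(Y-c)\,\emptyset .
\]
\end{theorem}

A compressing disc makes $\emptyset$ an eigenvector of exactly this forbidden kind. So does condition (2) of Theorem \ref{thm:main}, after evaluation in $\Sph$. This is how the two theorems lead to the main one.

\subsection{Earlier work}

The closest result that we know is the asymptotic faithfulness of the quantum representations of mapping class groups \cite{An,FWW}. It identifies the compressing discs of a manifold that is already known to be a handlebody. In Theorem \ref{thm:main} the exterior is arbitrary. For knots, the unknot is detected by the $A$-polynomial \cite{DG} and by Khovanov homology \cite{KM}, in both cases through gauge theory. The preprint \cite{CC} claims that the Jones polynomial of the knot itself detects the unknot. We have not verified that claim and we do not use it.

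Several ideas come from elsewhere.
\begin{itemize}
\item Theorem \ref{thm:triang} adapts Lackenby's construction of taut ideal triangulations \cite{La}. The new point is the absence of loops.
\item Our relations are three-dimensional versions of the exchange relations in Muller's skein algebra \cite{Mu}. They are close to Dimofte's quantised gluing equations \cite{Di} and to the quantum trace of \cite{GY}, and Proposition \ref{prop:NZ} is a version of the symplectic relations of Neumann and Zagier \cite{NZ}.
\item The transparency of skeins at roots of unity is due to Bonahon--Wong \cite{BoW} and, for arcs, to L\^e--Paprocki \cite{LP}.
\item Theorem \ref{thm:exp} is a statement about the roots of a $b$-function. Its proof is modelled on the non-resonance arguments for hypergeometric systems \cite{GKZ} and on the one-sided bounds of McGerty and Nevins \cite{MN}.
\end{itemize}

We do not prove the volume conjecture or the AJ conjecture for the colored Jones polynomial. Our method also leaves the following open.

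\begin{question}
Does Theorem \ref{thm:main} hold for all disconnected $V$? Is there an analogous sphere theorem, by which the colored Jones polynomials would detect split links?
\end{question}

\subsection{Outline of the paper}

Section \ref{sec:prelim} collects what we need about skein modules and sutured manifolds. We prove Theorem \ref{thm:triang} in Section \ref{sec:taut}. In Section \ref{sec:ptolemy} we derive the relations (Lemma \ref{lem:ptolemy}) and their symplectic properties (Proposition \ref{prop:NZ}). We prove Theorem \ref{thm:exp} in Section \ref{sec:exp}, and Theorem \ref{thm:main} with its corollaries in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Skein modules of marked manifolds}

We follow \cite{Mu,LP}, up to a quarter turn of the framing at the endpoints. Let $R=\Z[A^{\pm1/2}]$. A \textit{marking} of an oriented $3$-manifold $M$ is an oriented interval in $\partial M$. Near a marking we picture $M$ to the north of a wall, with the marking running from left (west) to right (east) and the third direction pointing up.

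Given finitely many disjoint markings, a \textit{tangle} is a framed $1$-submanifold whose ends lie on the markings and are framed upwards. The skein module $\cS(M)$ is the $R$-module spanned by isotopy classes of tangles, modulo the two Kauffman relations and a third one: a tangle vanishes if it contains a small arc joining two adjacent points of one marking. In the Kauffman relation, the smoothing with coefficient $A$ is the one that turns left from the upper strand.

Let $t'$ be obtained from a tangle $t$ by moving one end to the right past an adjacent end. This creates a crossing, one of whose smoothings vanishes. Hence
\begin{equation}\label{eq:move}
t=A\,t'\ \text{ if the end passes over},\qquad t=A^{-1}t'\ \text{ if it passes under}.
\end{equation}

An \textit{$n$-band} consists of $n$ parallel copies of a framed arc, with consecutive ends on the markings.

\begin{lemma}\label{lem:band}
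Suppose that $A$ is specialised so that $A^n=1$. The class of a tangle containing an $n$-band does not change when another strand passes through the band, nor when an end of the band moves past another end.
\end{lemma}

\begin{proof}
The second claim follows from \eqref{eq:move}. For the first, resolve the $n$ crossings of the strand with the band. If two consecutive crossings are resolved differently, two adjacent strands of the band are joined by a turn-back. This slides along the band to a marking, so the term vanishes. Two terms remain, with coefficients $A^n$ and $A^{-n}$, and switching the crossings exchanges these coefficients.
\end{proof}

\begin{lemma}\label{lem:ball}
Let $\Ball\subset\Sph$ be a ball with markings, and let $B$ be the complementary ball.
\begin{enumerate}
\item The $R$-module $\cS(\Ball)$ is free.
\item Let $s$ be a linear combination of tangles with the same ends. If $\langle s\cup t\rangle=0$ for all tangles $t$ in $B$ with these ends, then $s=0$ in $\cS(\Ball)$.
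\item Let $A^{1/2}=\zeta$ be a root of unity whose order is a power of $2$. A tangle made of arcs, each joining two different markings, is non-zero in $\cS(\Ball)\otimes_R\Z[\zeta]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Place the markings along the equator. With fixed ends and only the Kauffman relations, the skein module of the ball is free on the crossingless diagrams, and its pairing with tangles in $B$ is non-degenerate over $\Q(A)$ \cite{Li}. The third relation kills exactly the basis diagrams with a chord from a marking to itself. This gives (1) and (2).

For (3), give each marking $v$ a generic vector $a_v$ in the plane over $\mathbb F_2$. Send $\zeta$ to $1$, a tangle with a closed component to $0$, and any other tangle to the product of $\det(a_v,a_w)$ over its arcs $vw$. This respects the relations. Indeed, a crossing of two distinct arcs gives the Pl\"ucker relation modulo $2$. A self-crossing of an arc gives the same arc plus a term with a closed component. In all other cases both sides vanish. The tangle in the statement is sent to a non-zero polynomial.
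\end{proof}

\subsection{Sliding over a curve}

A \textit{slide} of a link $L\subset V$ over a curve $\lambda\subset\partial V$ is a band sum, inside $V$, of a component of $L$ with a parallel copy of $\lambda$.

\begin{lemma}\label{lem:slide}
If $(V,\lambda)$ satisfies condition (2) of Theorem \ref{thm:main}, then slides over $\lambda$ do not change the bracket.
\end{lemma}

\begin{proof}
Let $A$ be a primitive $4r$-th root of unity and let $\omega$ be the Kirby colour. Applying (2) to parallel copies of $\lambda$ gives $\langle L\cup\lambda_\omega\rangle=\langle\omega\rangle\langle L\rangle$, where $\langle\omega\rangle\neq0$ is the value of the unknot coloured by $\omega$. The left side is invariant under slides \cite[Chapter 13]{Li}. So the brackets of $L$ and of a slide of $L$ agree at infinitely many values of $A$.
\end{proof}

\subsection{Sutured manifolds}

In a \textit{sutured manifold} $(M,\gamma)$, a union of circles $\gamma$ divides $\partial M$ into two surfaces $R_+$ and $R_-$, cooriented outwards and inwards respectively. It is \textit{balanced} if $M$ has no closed component, $\gamma$ meets every component of $\partial M$, and $\chi(R_+)=\chi(R_-)$. It is \textit{taut} if $M$ is irreducible and $R_\pm$ are incompressible and minimise the Thurston norm in $H_2(M,N(\gamma))$.

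Call a cooriented surface $S\subset M$ \textit{good} if it has no closed component, is transverse to $\gamma$, and each of its boundary circles meets both $R_+$ and $R_-$. The points of $S\cap\gamma$ are its \textit{corners}, and the arcs of $\partial S$ between them are its \textit{sides}. Decomposing along $S$ gives a sutured manifold $(M',\gamma')$. Its surface $R'_\pm$ is the union of $R_\pm$, cut along the sides, and of a copy $S_\pm$ of $S$. Each side appears once as an arc of $\gamma'$ and once in the interior of $R'_+$ or $R'_-$.

\begin{theorem}[Gabai, Juh\'asz]\label{thm:gabai}
Every taut balanced sutured manifold can be reduced to a union of balls, each with one suture, by finitely many decompositions along good surfaces.
\end{theorem}

A hierarchy ending in a product is given by \cite[Theorem 4.2]{Ga}, in the form \cite[Theorem 8.2]{Ju}. Its surfaces can be made good by \cite[Lemma 4.5]{Ju}, and the product is then cut along product discs.

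We can add two corners to any boundary circle of a good surface without changing the decomposition. Near a corner, push $\partial S$ across $\gamma$ in a zigzag, so that the new bigon in $R_+$ lies on the side of $S_+$ and the new bigon in $R_-$ lies on the side of $S_-$. These bigons are absorbed by $S_+$ and $S_-$.

\section{Loop-free taut triangulations}\label{sec:taut}

Our triangulations are obtained by gluing simplices along faces, and need not be simplicial.

\begin{definition}\label{def:taut}
A taut triangulation of $(M,\gamma)$ is a triangulation of $M$ with all vertices on $\gamma$, having $\gamma$ as a union of edges, together with a coorientation of its faces, called upward, which extends those of $R_\pm$. We require the following.
\begin{enumerate}
\item Each tetrahedron has two upper and two lower faces.
\item The link of each vertex can be drawn in the plane so that its edges are graphs of functions, cooriented upwards, and its vertices have distinct abscissae. The upper boundary of the drawing is the part in $R_+$, and the lower boundary is the part in $R_-$.
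\end{enumerate}
\end{definition}

We draw links so that the boundary orientation of the faces runs from left to right, with horizontal tangents at the vertices.

\subsection{Labelled surfaces}

When we cut along a surface, we must remember which vertices will be glued back together.

A \textit{labelling} of a closed $1$-manifold $\gamma$ consists of a finite set $Z\subset\gamma$ with an equivalence relation, and of a division of the components of $\gamma\smallsetminus Z$ into \textit{free} and \textit{rigid} ones. We require that each circle contains a free component, that each point of $Z$ is an end of a free component, and that each rigid component is an arc with inequivalent ends. Points of free components are called free, and are equivalent only to themselves.

A triangulation of a surface with boundary $\gamma$, or of a manifold with sutures $\gamma$, is \textit{proper} if its vertex set consists of $Z$ and some free points, and no edge joins equivalent vertices. For $Z=\emptyset$, proper means loop-free.

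Let $F$ be a compact oriented surface with labelled boundary and no closed component. If we cut $F$ along an arc with distinct free ends, we get another such surface: the two copies of each end are equivalent points of $Z$, and the two copies of the arc are rigid.

A \textit{stabilisation} of a triangulation of $F$ adds a new vertex on a free boundary edge, by attaching a triangle along this edge. Two proper triangulations are \textit{equivalent} if they have stabilisations that are related by flips through proper triangulations. This relation is transitive. Indeed, stabilisations commute with flips, and two ways of adding the same vertices differ only inside polygons whose vertices are pairwise inequivalent.

\begin{lemma}\label{lem:surface}
The surface $F$ has a proper triangulation, and any two are equivalent.
\end{lemma}

\begin{proof}
For existence, cut $F$ into discs along arcs with distinct free ends, and add enough free vertices. Each disc has a free vertex, which is equivalent to no other corner of that disc. Triangulate the disc by the fan from this vertex.

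For uniqueness we use the following observation.

$(*)$ \textit{Two proper triangulations are equivalent if they agree outside a polygon one of whose sides is a free boundary edge.}

To see this, add a new vertex $u$ on that side. Both triangulations of the polygon can be changed into the fan from $u$ by flips, each of which creates an edge joining $u$ to another corner. These edges are proper.

We may assume that $F$ is connected, and we argue by induction on its first Betti number. For a disc, stabilise to get the same vertex set and apply $(*)$. Otherwise, call an arc \textit{useful} if it has distinct free ends and is not homotopic into $\partial F$. By induction applied to the cut surface, all proper triangulations containing a given useful arc are equivalent. Two disjoint useful arcs lie in a common proper triangulation.

Any two useful arcs $\alpha,\beta$ are joined by a chain of useful arcs in which consecutive ones are disjoint. This is the usual surgery argument \cite{Hat}. Surger $\beta$ along the segment of $\alpha$ from an end to the first intersection point. The two resulting arcs have free ends, miss $\beta$, and meet $\alpha$ in fewer points, and at least one of them is useful.

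It remains to show that every proper triangulation is equivalent to one containing a useful arc. It has an edge $ac$ that is not homotopic into $\partial F$. As there are no loops, the triangles at $a$ form a polygon, and one of the two boundary edges at $a$ is free. By $(*)$ we may add a free vertex $b$ on this edge and use the fan from $b$. This replaces $ac$ by a parallel edge $bc$. Repeating this at $c$ gives a useful arc.
\end{proof}

\subsection{Induction along a hierarchy}

\begin{lemma}\label{lem:adjust}
Suppose that $(M,\gamma)$, with labelled sutures, has a proper taut triangulation. Let $\Delta_\pm$ be proper triangulations of $R_\pm$. Then $(M,\gamma)$ has a proper taut triangulation containing every interior edge of $\Delta_+$ and $\Delta_-$.
\end{lemma}

\begin{proof}
A flip on $R_+$ is realised by gluing a tetrahedron onto two adjacent triangles of $R_+$. To stabilise $R_+$ by a new vertex $w$ on a free edge $ab$, glue a tetrahedron $abcw$ onto the triangle $abc$ of $R_-$. Its face $abw$ joins $R_+$, and its faces $awc$, $wbc$ join $R_-$. This keeps every interior edge of $R_-$.

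Both operations add one triangle along the top or the bottom of each link involved, or create a link with a single triangle. So the triangulation stays taut. By Lemma \ref{lem:surface} we can turn the triangulation of $R_+$ into a stabilisation of $\Delta_+$. We then do the same for $R_-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:triang}]
By Lemma \ref{lem:adjust}, it suffices to show that $(M,\gamma)$ has a proper taut triangulation for every labelling of $\gamma$. We use induction on the length of a hierarchy given by Theorem \ref{thm:gabai}.

Let $M$ be a ball with one suture. Choose vertices $u,u',w_1,\dots,w_l$ in cyclic order, with $l\geq2$, so that they include $Z$, consecutive ones are inequivalent, and $u,u'$ are free. The tetrahedra $uu'w_iw_{i+1}$ form a proper taut triangulation, whose boundary consists of the fans from $u$ and from $u'$.

Now let $S$ be the first surface of the hierarchy. Slide its corners along $\gamma$ so that they are free points. By Lemma \ref{lem:surface}, $S$ has a loop-free triangulation. After stabilising it and adding corners, we may assume that its vertices are the corners.

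Label $\gamma'$ as follows. The set $Z'$ consists of $Z$ and of two equivalent copies of each corner. The sides of $S$ are rigid, and the pieces of $\gamma$ keep their type. Every new point of $Z'$ is an end of a free arc, so this is a labelling. Triangulate $R'_\pm$ using the chosen triangulation on $S_\pm$ and any proper triangulation on the rest.

By induction and Lemma \ref{lem:adjust}, $(M',\gamma')$ has a proper taut triangulation containing the interior edges of these triangulations. Since $S_\pm$ has no free edge, it carries exactly the chosen triangulation. Gluing $S_+$ to $S_-$ gives a proper triangulation of $M$.

Only the links at the corners change. Each is the union of two links, glued along a path that is the right part of the top of one and the left part of the bottom of the other, or the mirror image of this. After reparametrising the horizontal axis, the two drawings fit together. So the triangulation is taut.
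\end{proof}

\section{Quantum gluing equations}\label{sec:ptolemy}

In this section and the next, $X$ is a loop-free taut triangulation of $(M,\gamma)$, with $N$ tetrahedra and $m$ vertices. Let $\Lambda=\Z^{X^1}$ be the free abelian group on its edges, and let $\Lambda_+$ be the set of non-negative vectors.

\subsection{Weyl operators}

Equip $\cH=(\Lambda\oplus\Lambda^*)\otimes\Q$ with the symplectic form
\[
\omega\big((u,\xi),(u',\xi')\big)=\xi(u')-\xi'(u).
\]
We call $u$ the \textit{shift} of $h=(u,\xi)$. Let $R[\Lambda]$ be the free module with basis $[k]$, $k\in\Lambda$, and put $\emptyset=[0]$. An integral vector $h$ acts on it by the \textit{Weyl-ordered monomial}
\[
\W(h)[k]=A^{\xi(k+u/2)}\,[k+u].
\]
These operators satisfy $\W(h)\W(h')=A^{\omega(h,h')/2}\,\W(h+h')$.

\subsection{Tangles along the edges}

Truncate the vertices of $X$, so that their links become discs in $\partial M$. Place a marking in each link, running from its left end to its right end. A tangle that ends in the links at points with distinct abscissae defines an element of $\cS(M)$, by sliding its ends vertically onto the markings in a collar.

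For $k\in\Lambda_+$, let $\sk[k]\in\cS(M)$ be the union of a horizontal $k_e$-band along each edge $e$, framed upwards. We extend $\sk$ linearly to $R[\Lambda_+]$.

Each vertex $p$ of a link is an end of some edge $e$, and we write $k_p=k_e$. For an edge $s$ of a link, set
\[
\sigma_s(k)=\sum_{r\text{ below }s}k_r-\sum_{r\text{ above }s}k_r,
\]
where $r$ runs over the vertices of that link whose abscissa lies strictly between those of the ends of $s$. Suppose that an additional end moves along $s$ from left to right, without crossing the bands at the ends of $s$. By \eqref{eq:move}, the old tangle equals $A^{\sigma_s(k)}$ times the new one.

Let $T$ be a tetrahedron. Seen from above it is a square. Number its vertices $1,2,3,4$ counterclockwise, so that $13$ is the lower diagonal and $24$ the upper one. In the link of the vertex $i$, the corner triangle of $T$ has vertices $(i,i-1)$, $(i,i+2)$, $(i,i+1)$ from left to right. Let $\sigma_i^-$ and $\sigma_i^+$ be the forms $\sigma_s$ of the sides that join the middle vertex to the left one and to the right one. As $X$ is loop-free, these forms vanish on the six edges of $T$. With $\kappa_T(k)=k_{13}+k_{24}$, define
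\begin{align*}
z_T&=\big(e_{12}+e_{34}-e_{13}-e_{24},\ \ \kappa_T+\sigma_1^+-\sigma_2^-+\sigma_3^+-\sigma_4^-\big),\\
z''_T&=\big(e_{14}+e_{23}-e_{13}-e_{24},\ -\kappa_T-\sigma_1^-+\sigma_2^+-\sigma_3^-+\sigma_4^+\big),\\
D_T&=1-\W(z_T)-\W(z''_T).
\end{align*}
Note that $\omega(z_T,z''_T)=-4$.

\begin{lemma}\label{lem:ptolemy}
For every $k\in\Lambda_+$, we have $\sk\big(D_T[k+e_{13}+e_{24}]\big)=0$.
\end{lemma}

\begin{proof}
Add to $\sk[k]$ a copy of $13$ just above its band, on the side facing the vertex $2$. Add a copy of $24$ just below its band, on the side facing the vertex $1$. The result is $\sk[k+e_{13}+e_{24}]$. The two new arcs cross once inside $T$, and we resolve this crossing.

The smoothing with coefficient $A$ has arcs $12$ and $34$. We move their four ends to the corresponding bands.
\begin{itemize}
\item At the vertex $1$, the end moves right, contributing $\sigma_1^+(k)$ to the exponent of $A$.
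\item At $2$ it moves left, contributing $-\sigma_2^-(k)$.
\item At $3$ it moves right, first over the band $13$, contributing $k_{13}+\sigma_3^+(k)$.
\item At $4$ it moves left, first under the band $24$, contributing $k_{24}-\sigma_4^-(k)$.
\end{itemize}
So this term is $A^{1+\kappa_T+\sigma_1^+-\sigma_2^-+\sigma_3^+-\sigma_4^-}\sk[k+e_{12}+e_{34}]$, with the forms evaluated at $k$.

For the other smoothing, the end at $1$ moves left over the band $13$, the end at $2$ moves right under the band $24$, the end at $3$ moves left and the end at $4$ moves right. This gives $A^{-1-\kappa_T-\sigma_1^-+\sigma_2^+-\sigma_3^-+\sigma_4^+}\sk[k+e_{14}+e_{23}]$.

The form $\kappa_T$ takes the value $\kappa_T(k)+1$ at the midpoint of $k+e_{13}+e_{24}$ and $k+e_{12}+e_{34}$, and likewise for the other term. Hence the two terms are the images of $\W(z_T)[k+e_{13}+e_{24}]$ and $\W(z''_T)[k+e_{13}+e_{24}]$.
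\end{proof}

\subsection{Boundary operators}

For a boundary edge $e$, put
\[
h_e=(e,\xi_e),\qquad \xi_e(k)=\pm\sum_{p\text{ end of }e}\Big(\frac{k_p}{2}+\sum_{r\text{ left of }p}k_r\Big),
\]
where $r$ runs over the link containing $p$. The sign is $+$ if $e\subset R_+$, including the sutures, and $-$ otherwise.

Let $\ell_e$ be the operator on $\cS(M)$ that pushes a tangle away from the boundary and adds a copy of $e$ in a collar, with its ends at the far left of the markings. To bring this copy next to the band of $e$, we move its ends to the right, over the other ends if $e\subset R_+$ and under them otherwise. At exactly one of its two ends it has to pass the band of $e$ itself. By \eqref{eq:move} we get
\begin{equation}\label{eq:stack}
\sk\big(\W(h_e)[k]\big)=A^{\pm1/2}\,\ell_e\big(\sk[k]\big)\qquad(k\in\Lambda_+),
\end{equation}
with the same sign as in $\xi_e$.

For a vertex $v$ of $X$, let $\deg_v(k)$ be the sum of the $k_p$ over the link of $v$. Let $\cH_T$ be the plane spanned by $z_T$ and $z''_T$. Let $\cH_\partial$ be the span of all the $h_e$ and all the $(0,\deg_v)$.

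\begin{proposition}\label{prop:NZ}
We have an orthogonal direct sum $\cH=\cH_\partial\oplus\bigoplus_T\cH_T$.
\end{proposition}

\begin{proof}
We compute link by link. Treat the $k_p$ in one link as independent variables, with the corresponding form $\omega_v$, so that $\omega=\sum_v\omega_v$ on the vectors that we consider. For an edge $s$ of the link, going from $p$ to $p'$, put $h_s=(p'-p,\sigma_s)$.

If the horizontal projections of $s$ and $s'$ have disjoint interiors, then $\omega_v(h_s,h_{s'})=0$. Suppose that they overlap, with $s$ weakly above $s'$. Each end of the overlap is either a common vertex, or an end of one edge lying strictly within the range of the other. This gives
\begin{equation}\label{eq:edges}
\omega_v(h_s,h_{s'})=\mathbf 1[\text{same left end}]-\mathbf 1[\text{same right end}].
\end{equation}

Let $\tau$ be a triangle of the link, with vertices $p,p^\circ,p'$ from left to right. Put $\varepsilon=1$ if $p^\circ$ is below the side $pp'$, and $\varepsilon=-1$ otherwise. Define
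\[
g^-_\tau=h_{pp^\circ}+(0,\tfrac\varepsilon2k_{p^\circ}),\qquad g^+_\tau=h_{p^\circ p'}+(0,\tfrac\varepsilon2k_{p^\circ}).
\]
In terms of the four corner triangles of $T$, we have $z_T=g_1^+-g_2^-+g_3^+-g_4^-$ and $z''_T=-g_1^-+g_2^+-g_3^-+g_4^+$.

Let $\tau\neq\tau'$, and let $g=\alpha g_\tau^-+\beta g_\tau^+$ and $g'=\alpha'g^-_{\tau'}+\beta'g^+_{\tau'}$. Write $g(p)$ for the coefficient of $p$ in the shift of $g$. Let $\eta_p(\tau)$ be $1$, $0$ or $-1$ according as $p$ is the left, middle or right vertex of $\tau$. We claim that
\begin{equation}\label{eq:local}
\omega_v(g,g')=\sum_{p\in\tau\cap\tau'}\pm\frac{\eta_p(\tau)+\eta_p(\tau')}{2}\;g(p)\,g'(p),
\end{equation}
where the sum is over common vertices and the sign is $+$ when $\tau$ is above $\tau'$.

Indeed, both \eqref{eq:edges} and the terms $k_{p^\circ}/2$ contribute only at common vertices. If $p$ is the middle vertex of neither triangle, the claim at $p$ is \eqref{eq:edges}. If $p$ is the middle vertex of $\tau$ and the left vertex of $\tau'$, with $\tau$ above, the contribution is $\beta\alpha'-\frac12(\alpha+\beta)\alpha'=\frac12g(p)g'(p)$. The reflected cases are the same. If $p$ is the middle vertex of both, with $\tau$ above, it is $(\beta\beta'-\alpha\alpha')+(\alpha\alpha'-\beta\beta')=0$.

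Now let $T\neq T'$. A common vertex of two of their corner triangles is an end of a common edge. At the two ends of this edge, left and right are exchanged, while up and down and the coefficients $g(p),g'(p)$ are unchanged. So the two terms of \eqref{eq:local} cancel, and $\cH_T\perp\cH_{T'}$.

At each end $p$ of a boundary edge $e$, the vector $h_e$ is $g^-_\tau$ for a virtual triangle $\tau$. This triangle lies just above or just below the whole link, has $p$ as its middle vertex, and its other two vertices carry no variable. The same cancellation gives $h_e\perp\cH_T$. Also $(0,\deg_v)\perp\cH_T$, since the shifts of $z_T$ and $z_T''$ have degree zero at every vertex.

Finally we count dimensions. Let $E_\partial$ be the number of boundary edges. The forms $\deg_v$ are independent, because every vertex lies in a triangle with three distinct vertices. Hence $\dim\cH_\partial=E_\partial+m$. The identity $2\chi(M)=\chi(\partial M)$ gives $2|X^1|=2N+E_\partial+m$. As each $\cH_T$ is a symplectic plane, the proposition follows.
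\end{proof}

In particular the $D_T$ commute with each other and with the $\W(h_e)$.

\begin{definition}
Let $\K=\Q(A^{1/2})$ and let $\Gamma$ be the lattice generated by the $h_e$. The boundary torus $\cA_X$ is the $\K$-span of the $\W(h)$ for $h\in\Gamma$. The gluing module is the $\cA_X$-module
\[
\cN_X=\K[\Lambda]\Big/\sum_TD_T\,\K[\Lambda].
\]
The degree of $\W(h)$ at a vertex $v$ is $\deg_v$ of the shift of $h$.
\end{definition}

\section{Exponents of the gluing module}\label{sec:exp}

In this section we prove Theorem \ref{thm:exp}. Write $Y=\W(y)$, and let $\Gamma_0=\{h\in\Gamma:\omega(y,h)=0\}$. Since $Y$ is not central, $\Gamma/\Gamma_0\cong\Z$. Choose $x\in\Gamma$ generating this quotient, in such a way that
\[
n:=\omega(y,x)\ \text{ has the sign opposite to that of } j.
\]
Let $u_x$ be the shift of $x$. Let $\cA_0$ be the span of $\W(\Gamma_0)$, and let $\cA^+=\bigoplus_{i\geq0}\W(x)^i\cA_0$. Both rings are Noetherian, and $Y$ is central in $\cA_0$. The shifts of $\Gamma_0$ form a saturated sublattice $\Lambda_0\subset\Lambda$, isomorphic to $\Gamma_0$.

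The aim is a relation $b(Y)\emptyset\in\W(x)\cA^+\emptyset$ with $b(c)\neq0$. We obtain it by pushing $\emptyset$ far in the direction $u_x$, one layer of monomials at a time.

\begin{proof}[Proof of Theorem \ref{thm:exp}]
\mbox{}

\underline{Step 1: A family of finitely generated submodules}

Let $u_T,u''_T$ be the shifts of $z_T,z''_T$. For a linear form $\nu$ on $\Lambda/\Lambda_0$, put
\[
\mathrm h_T(\nu)=\max\big(0,\nu(u_T),\nu(u''_T)\big),\qquad \mathrm h(\nu)=\sum_T\mathrm h_T(\nu)\ \geq\ 0 .
\]
Choose a complete rational fan in $(\Lambda/\Lambda_0)^*\otimes\R$ such that every $\mathrm h_T$ is linear on every cone. We identify its rays with their primitive integral generators.

Let $\psi$ be an integer-valued function on the rays, $\sigma$ a cone, and $J$ a set of tetrahedra. Let $K(\psi,\sigma)^J\subset\K[\Lambda]$ be the span of the $[k]$ such that
\[
\nu(k)+\sum_{T\in J}\mathrm h_T(\nu)\leq\psi(\nu)\qquad\text{for all rays $\nu$ of $\sigma$}.
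\]
For $T\in J$, the operator $D_T$ maps $K(\psi,\sigma)^J$ to $K(\psi,\sigma)^{J\smallsetminus T}$. We get a subcomplex $K(\psi,\sigma)$ of the Koszul complex of the commuting operators $D_T$, with $J$ placed in degree $-|J|$. Let $C(\psi)$ be the total complex of the \v Cech complex of the $K(\psi,\sigma)$, for the cover by maximal cones. It is a bounded complex of $\cA_0$-modules.

If all the inequalities are dropped, the \v Cech complex becomes quasi-isomorphic to the Koszul complex, whose $H^0$ is $\cN_X$. Let $U(\psi)\subset\cN_X$ be the image of $H^0(C(\psi))$. It has the following properties.
\begin{enumerate}
\item[(a)] $U(\psi)$ increases with $\psi$, and $\W(x)U(\psi)=U(\psi')$ with $\psi'(\nu)=\psi(\nu)+\nu(u_x)$.
\item[(b)] $\emptyset\in U(0)$.
\item[(c)] $U(\psi)$ is a finitely generated $\cA_0$-module.
\end{enumerate}
Property (a) is clear. For (b), the constant \v Cech cochain $[0]$ with $J=\emptyset$ is a cocycle.

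For (c), fix $J$. The \v Cech complex splits over the classes in $\Lambda/\Lambda_0$. Each summand is a free $\cA_0$-module of rank one, tensored with one weight space of the \v Cech complex of an invariant Weil divisor on the toric variety of the fan. This variety is complete, so the cohomology of that coherent sheaf has finite dimension \cite[Chapter 9]{CLS}. Hence the \v Cech cohomology is finitely generated for each $J$, and so is the cohomology of $C(\psi)$.

\underline{Step 2: Removing one layer}

Let $\nu$ be a ray with $\nu(u_x)<0$, and suppose that $r:=\psi(\nu)\leq0$. Let $\psi'$ be obtained by lowering the value at $\nu$ to $r-1$. We claim that there is a Laurent polynomial $b$ with
\begin{equation}\label{eq:layer}
b(c)\neq0\qquad\text{and}\qquad b(Y)\,U(\psi)\subset U(\psi').
\end{equation}
By the long exact sequence, it suffices to find such a $b$ for which $b(Y)$ kills the cohomology of $C(\psi)/C(\psi')$. This complex has a finite filtration whose pieces are shifts of the complexes $K(\psi,\sigma)/K(\psi',\sigma)$, for cones $\sigma$ containing $\nu$. So it suffices to treat one such cone.

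Let $\mathcal L$ be the span of the $[k]\in K(\psi,\sigma)^\emptyset$ with $\nu(k)=r$. For each $T$, let $D_T^\nu$ be the sum of the terms of $D_T$ whose shift maximises $\nu$. Choose a term $M_T$ of $D_T$ whose shift maximises all forms in $\sigma$. Multiplication by $\prod_{T\in J}M_T$ identifies $K(\psi,\sigma)/K(\psi',\sigma)$ with the Koszul complex of the operators
\[
E_T=D_T^\nu M_T^{-1}\qquad\text{acting on }\mathcal L .
\]
Each $E_T$ acts by zero on the cohomology of this complex. If some $D_T^\nu$ has a single term, then $E_T=1$ and the cohomology vanishes. Assume that this is not the case.

By Proposition \ref{prop:NZ} we can write $(0,\nu)=\nu_\partial+\sum_T\nu_T$, with $\nu_\partial\in\cH_\partial$ and $\nu_T\in\cH_T$. Each component is determined by the fact that $\omega((0,\nu),h)$ is the value of $\nu$ on the shift of $h$. As $\nu$ vanishes on $\Lambda_0$ and $Y$ has degree zero at every vertex, we find
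\[
\nu_\partial=t\,y,\qquad t=\nu(u_x)/n .
\]
By the choice of $x$, we have $tj>0$.

If $D_T^\nu=D_T$, then $\nu_T=0$ and $\mathrm h_T(\nu)=0$. Otherwise $D_T^\nu$ has two terms. Then $\nu_T=t_Tv_T$ with $t_T\in\Q$, and $E_T$ is a non-zero multiple of $\W(v_T)^{\pm1}-\beta_T^{\pm1}$, where $v_T$ and $\beta_T$ are as follows.
\begin{center}
\begin{tabular}{c|c|c|c}
$D_T^\nu$ & $v_T$ & $\beta_T$ & $\mathrm h_T(\nu)$\\ \hline
$1-\W(z_T)$ & $z_T$ & $1$ & $0$\\
$1-\W(z''_T)$ & $z''_T$ & $1$ & $0$\\
$-\W(z_T)-\W(z''_T)$ & $z_T-z''_T$ & $-A^{-2}$ & $-4t_T$
\end{tabular}
\end{center}
In the last line we used $\W(z_T)=A^2\,\W(z_T-z''_T)\W(z''_T)$ and $\nu(u_T)=\omega(\nu_T,z_T)=-4t_T$.

Let $\mu>0$ be an integer such that $\mu t$ and all the $\mu t_T$ are even integers. In all three cases, $\beta_T^{\mu t_T}=A^{\mu\mathrm h_T(\nu)/2}$. The vectors $y$ and $v_T$ are pairwise orthogonal, so
\[
\W(0,\mu\nu)=Y^{\mu t}\prod_T\W(v_T)^{\mu t_T}.
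\]
The left side acts on $\mathcal L$ by the scalar $A^{\mu r}$. For each $T$, the operator $\W(v_T)^{\pm1}$ that occurs in $E_T$ preserves $\mathcal L$, and acts on the cohomology by $\beta_T^{\pm1}$. Move to the left side the factors that are negative powers of these operators. We obtain an identity between operators on $\mathcal L$ which commute with every $E_T$. On cohomology it gives
\[
A^{\mu(\mathrm h(\nu)/2-r)}\,Y^{\mu t}-1=0 .
\]
At $Y=c$, the exponent of $A$ in the first term is $\mu(\mathrm h(\nu)/2-r+tj)$. This is positive, since $\mathrm h(\nu)\geq0$, $r\leq0$ and $tj>0$. This proves \eqref{eq:layer}.

\underline{Step 3: A relation for $\emptyset$}

Let $s\geq1$. Starting from $\psi=0$, use \eqref{eq:layer} repeatedly to reach the function $\min(0,s\,\nu(u_x))$. By (a) and (b), we get a Laurent polynomial $b_s$ with
\[
b_s(c)\neq0,\qquad b_s(Y)\,\emptyset\in\W(x)^s\,U(0).
\]
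By (c), $U^+=\cA^+U(0)$ is a Noetherian $\cA^+$-module. Its submodules $U^+\cap\W(x)^{-s}\cA^+\emptyset$ increase with $s$, so those of index $s-1$ and $s$ agree for some $s$. The element $\W(x)^{-s}b_s(Y)\emptyset$ lies in the latter, and hence in the former. With $b=b_s$, this gives
\[
b(Y)\,\emptyset=\sum_{i=1}^I\W(x)^ia_i\,\emptyset\qquad\text{for some }a_1,\dots,a_I\in\cA_0 .
\]

\underline{Step 4: End of the proof}

Put $g(Y)=\prod_{i=1}^I(Y-A^{in}c)$, so that $g(c)\neq0$. Since $Y\W(x)=A^n\W(x)Y$, we have
\[
g(Y)\,\W(x)^ia_i=\W(x)^ia_i\,g(A^{in}Y)\in\cA_X(Y-c).
\]
Hence $g(Y)b(Y)\emptyset\in\cA_X(Y-c)\emptyset$. As $g(Y)b(Y)-g(c)b(c)$ lies in $\cA_X(Y-c)$ and $g(c)b(c)\neq0$, the theorem follows.
\end{proof}

\begin{remark}
The function $\mathrm h_T/2$ is the support function of half the Newton triangle of $D_T$. Barycentric coordinates identify this triangle with the triples of non-negative angles of sum $\pi$, and the flat tetrahedron is the vertex $0$. The inequality $\mathrm h(\nu)\geq0$ thus expresses that $X$ carries non-negative angles. It takes the place of the decay estimate that an angle structure provides for the state integrals of \cite{AK,BAW}.
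\end{remark}

\section{Proof of the loop theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume that $(V,\lambda)$ satisfies (2), and that $\lambda$ bounds no disc in the exterior of $V$. We will derive a contradiction. Let $\mathsf A\subset\partial V$ be an annular neighbourhood of $\lambda$.

\underline{Step 1: Reduction to a taut sutured manifold}

Condition (2) persists if we enlarge $V$ by a $2$-handle attached away from $\mathsf A$, or by a $3$-handle, because links can be pushed off these handles. The curve $\lambda$ still bounds no disc in the smaller exterior. So we may assume that $\Sigma=\partial V\smallsetminus\operatorname{int}\mathsf A$ is incompressible in the exterior $M_0$ of $V$, and that $\partial V$ contains no sphere. Note that no component of $\Sigma$ is a disc.

Let $V_0=\mathsf A\times[0,1]$ be a collar of $\mathsf A$ in $V$. Choose an arc in the closure of $V\smallsetminus V_0$ with both ends on $\partial V_0$. In a compact connected orientable $3$-manifold without boundary spheres, every proper arc is homotopic, relative to its ends, to an arc whose exterior has incompressible boundary \cite[Theorem 1.1]{My}. So we may assume that the exterior $E$ of our arc has incompressible boundary.

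Let $H\subset V$ be the union of $V_0$ and a neighbourhood of the arc. This is a handlebody of genus two, and $(H,\lambda)$ satisfies (2). Its exterior is $M=E\cup_\Sigma M_0$, and $\partial M=\mathsf A\cup G$, where $G$ is a torus with two holes. The surface $\Sigma$ is $\pi_1$-injective on both sides, so $\pi_1E$ and the fundamental groups of the components of $M_0$ inject in $\pi_1M$. Thus $G$ is $\pi_1$-injective in $M$. So is $\mathsf A$, by Dehn's lemma in $M_0$.

Split $G$ along a curve into a pair of pants $R_-$ and a one-holed torus. Let $R_+$ be the union of this torus and $\mathsf A$. This defines a balanced sutured manifold $(M,\gamma)$, with three sutures and $\chi(R_\pm)=-1$.

We check that it is taut. The manifold $M$ is irreducible, because $H$ is connected, and $R_\pm$ are incompressible. Consider a surface homologous to $R_\pm$ in $H_2(M,N(\gamma))$, and cap off its boundary curves that are inessential in $N(\gamma)$. It then has an odd number of boundary curves, so some component has odd Euler characteristic. This component is not a disc, since the sutures are non-trivial in $\pi_1M$. Hence the surface has norm at least $1$, as required.

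\underline{Step 2: An eigenvector relation}

Choose one point on each boundary circle of $\mathsf A$. Let $d,d'$ be arcs of $\mathsf A$ with disjoint interiors that join these two points and differ by a Dehn twist along $\lambda$. They cut $\mathsf A$ into two discs. Adding a vertex on each boundary circle and using the fans from these vertices, we get a loop-free triangulation of $\mathsf A$ containing $d$ and $d'$. By Lemma \ref{lem:surface} and Theorem \ref{thm:triang}, $(M,\gamma)$ has a loop-free taut triangulation $X$ with $d$ and $d'$ among its edges.

The two arcs leave their two common ends in the same order with respect to the boundary orientation of $\mathsf A$. Name them so that $d$ is on the left in both links. Then $\omega(h_d,h_{d'})=-2$. Hence $Y=\W(h_{d'}-h_d)$ is non-central, and it has degree zero at every vertex.

Let $B\subset H$ be a ball meeting $\partial H$ in a disc that contains all the markings. Let $\Ball\supset M$ be the complementary ball. Composing $\sk$ with the inclusion gives a map
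\[
f\colon R[\Lambda_+]\longrightarrow\cS(\Ball).
\]

Up to framing, the arc $d'$ is a slide of $d$ over $\lambda$. This slide takes place in an inner layer of a collar of $\partial M$, away from any arcs that we add in the outer layers. Let $c_0=(-A^3)^i$ be the factor that accounts for the difference of framings. Closing up with any tangle in $B$ gives links in the union of $H$ and the collar, to which Lemma \ref{lem:slide} applies. By Lemma \ref{lem:ball}(2) and \eqref{eq:stack}, we obtain
\begin{equation}\label{eq:vanish}
f\big(\W(h)\,([d']-c_0[d])\big)=0
\end{equation}
whenever $h$ is a combination of the $h_e$ with non-negative integer coefficients.

Put $c=A^{-1}c_0=\pm A^{3i-1}$. Its exponent is not zero. Since $\W(h_d)Y=A^{-1}\W(h_{d'})$, we have
\[
\W(h_d)(Y-c)\,\emptyset=A^{-1/2}\big([d']-c_0[d]\big).
\]
We apply Theorem \ref{thm:exp} and clear denominators. This gives an identity in $R[\Lambda]$,
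\begin{equation}\label{eq:identity}
P\cdot\emptyset=Q\,\big([d']-c_0[d]\big)+\sum_TD_Tw_T,
\end{equation}
where $0\neq P\in R$, $w_T\in R[\Lambda]$, and $Q$ is an $R$-linear combination of the $\W(h)$ with $h\in\Gamma$.

\underline{Step 3: Specialisation at a root of unity}

We cannot apply $f$ to \eqref{eq:identity} directly, since it involves negative exponents. Specialise $A^{1/2}$ to a root of unity $\zeta$ whose order $n$ is a power of $2$, chosen so that $P(\zeta)\neq0$. Then translation by any element of $n\Lambda$ commutes with every $\W(h)$.

Let $a$ be a large multiple of $n$, and let $\mathbf 1\in\Lambda$ be the sum of all the edges. Translate \eqref{eq:identity} by $a\mathbf 1$ and apply $f$. For large $a$, the terms containing $D_T$ vanish by Lemma \ref{lem:ptolemy}.

The term containing $Q$ also vanishes. To see this, first translate along the boundary edges only. This translation equals $\W(a\sum_eh_e)$, with the sum over boundary edges. So for large $a$ the result is killed by $f$, by \eqref{eq:vanish}.

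Now let $e$ be an interior edge. By Lemma \ref{lem:band}, an $n$-band along $e$ can be pulled through all the other strands into a fixed position in a collar of $\partial\Ball$, with its ends at the far left of the markings. Hence there is a linear endomorphism $G_e$ of $\cS(\Ball)\otimes_R\Z[\zeta]$ such that
\[
f[k+ne]=G_e\big(f[k]\big)\qquad\text{for all }k\in\Lambda_+ .
\]
So translating along the interior edges preserves the kernel of $f$.

We are left with $P(\zeta)\,f[a\mathbf 1]=0$. The module $\cS(\Ball)\otimes_R\Z[\zeta]$ is free by Lemma \ref{lem:ball}(1), so $f[a\mathbf 1]=0$. But $X$ is loop-free, so every arc of this tangle joins two different markings. This contradicts Lemma \ref{lem:ball}(3).
\end{proof}

We conclude with the corollaries.

\begin{proof}[Proof of Corollary \ref{cor:free}]
Condition (2) of Theorem \ref{thm:main} depends only on the bracket function, which gives (1).

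Suppose that the exterior of $\iota$ is a handlebody, and choose discs that cut it into a ball. By (1), their boundaries bound discs in the exterior of $\iota'$, and these can be made disjoint by the usual innermost disc argument. The map $\iota'\circ\iota^{-1}$ extends over a neighbourhood of the discs. On both sides, what remains of $\Sph$ is bounded by a sphere, and so is a ball. Hence the map extends over $\Sph$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vassiliev}]
In cases (1), (3) and (4), let $H$ be a neighbourhood of the object. In case (2), let $H$ be the union of a neighbourhood of the tangle and of the ball outside it. In all cases the exterior is a handlebody, and Corollary \ref{cor:free} applies.

Set $A=e^\hbar$. A crossing change in the graph or tangle induces finitely many crossing changes in a link $L\subset H$, and each of these contributes a factor $A-A^{-1}$. So the coefficient of $\hbar^l$ in $\langle\iota(L)\rangle$ is a finite type invariant of order at most $l$.
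\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:knot}]
Let $V$ be a tubular neighbourhood of $K$ and let $\lambda$ be its longitude. If all the $J_{K,n}$ equal $1$, then $K$ has the bracket function of the unknot. By Corollary \ref{cor:free}, $\lambda$ bounds a disc in the exterior, and $K$ is trivial. So a non-trivial knot has $J_{K,l}\neq1$ for some $l$.

Habiro's cyclotomic expansion \cite{Hab} writes $J_{K,n}(q)$ as a sum of polynomials in $q^n+q^{-n}$, with coefficients in $\Z[q^{\pm1}]$ that do not depend on $n$. It follows that $J_{K,n}\equiv J_{K,l}$ modulo $q^{n-l}-1$. For large $n$, the polynomial $q^{n-l}-1$ does not divide $J_{K,l}-1$, and thus $J_{K,n}\neq1$.
\end{proof}

\end{document}
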